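\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{inthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[K\"ahlerness of moduli spaces of semistable sheaves]
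{K\"ahlerness of Moduli Spaces of Semistable Sheaves on Compact K\"ahler Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the moduli space of Gieseker semistable torsion-free sheaves
with fixed Chern character on a compact K\"ahler surface is a compact
K\"ahler space, for every K\"ahler class. Liu and Shen obtained this for K3
surfaces when the class is generic and the rank is prime to the first Chern
class, so that the space is smooth. For a K3 surface, a generic class, and
any Mukai vector of positive rank and positive square, the moduli space is
an irreducible symplectic variety. In particular, O'Grady's construction
yields hyperk\"ahler tenfolds over all K3 surfaces. Universal extensions
embed the moduli space in a space of Hermite--Einstein connections when the
surface is nonprojective of positive Picard number. Ratner's theorem settles
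Picard number zero and determines the deformation type.
\end{abstract}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Semistable sheaves on projective K3 surfaces produce two of the known
deformation types of compact hyperk\"ahler manifolds, as well as an infinite
series of singular irreducible symplectic varieties. O'Grady's tenfolds
\cite{OG} and the singular series \cite{KLS,PR2} both require strictly
semistable sheaves. Geometric invariant theory makes all these spaces
projective. When the surface has no ample line bundle, a K\"ahler metric must
be found by other means.

Perego--Toma \cite{PT} studied nonprojective K3 surfaces under two
hypotheses: the rank is prime to the first Chern class, and the K\"ahler class
is generic. All semistable sheaves are then slope stable, and they form a
compact manifold. Perego \cite[Conjecture~1.1]{Per} conjectured that this
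manifold is K\"ahler, and Liu--Shen \cite[Theorem~1]{LiuShen} proved it. We
remove both hypotheses and allow any compact K\"ahler surface.

We denote by $M_v(S,\omega)$ the coarse moduli space of Gieseker
$\omega$-semistable torsion-free sheaves with Mukai vector $v$, taken with
its reduced structure. It is constructed below in the form needed for the
metric.

\begin{inthm}\label{main}
Let $S$ be a compact K\"ahler surface, $\omega$ any K\"ahler class, and $v$ any
Mukai vector of positive rank. Then $M_v(S,\omega)$ is a compact K\"ahler
space, possibly empty.
\end{inthm}

For K3 surfaces we also identify these spaces. An \emph{irreducible
symplectic variety} is a normal compact K\"ahler variety with rational
singularities, with a holomorphic symplectic form on its regular locus which
generates the algebra of reflexive forms on every connected finite
quasi-\'etale cover.

\begin{inthm}\label{K3}
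Let $S$ be a K3 surface and let $v=mv_0$ be a Mukai vector of positive rank,
with $m\ge1$, $v_0$ primitive and $v_0^2>0$. Let $\omega$ be $v$-generic and
put $M=M_v(S,\omega)$.
\begin{enumerate}
\item[(i)] $M$ is an irreducible symplectic variety of dimension $v^2+2$,
whose regular locus is the stable locus. It is a locally trivial deformation
of a moduli space on a projective K3 surface with the same $m$ and $v_0^2$.
\item[(ii)] The Mukai homomorphism of the stable locus lifts to a Hodge
isometry $v^\perp\to H^2(M,\Z)$.
\item[(iii)] If $m=1$, then $M$ is a compact hyperk\"ahler manifold of
$K3^{[n]}$-type. If $m=v_0^2=2$, then $M$ is resolved by a compact
hyperk\"ahler manifold of $OG10$-type.
\end{enumerate}
\end{inthm}

The theorem of Liu--Shen is contained in the case $m=1$. They realize the
moduli space as a smooth limit of hyperk\"ahler manifolds, find a bimeromorphic
hyperk\"ahler model, and compare the curves on the two manifolds. For families
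over a disk, Li \cite{Li} has since removed the metric hypothesis from their
limit theorem. These arguments concern manifolds, and we do not use them.
Earlier work on semistable sheaves for K\"ahler polarizations includes Toma's
openness and properness results \cite{To1,To2}, the rank two moduli spaces of
Greb--Toma on projective manifolds \cite{GT}, and the spaces of polystable
bundles of Buchdahl--Schumacher \cite{BS1,BS2}.

The classical source of K\"ahler metrics is the Weil--Petersson form, which is
defined for slope stable vector bundles. We first show that bundles of larger
rank account for the whole Gieseker moduli space.

\begin{inthm}\label{embedding}
Let $S$ be a nonprojective compact K\"ahler surface with $\NS(S)_\Q\ne0$, and
let $\omega$ and $v$ be as in Theorem~\ref{main}. For a suitable K\"ahler class
$\omega'$, the space $M_v(S,\omega)$ is a compact analytic subspace of a moduli
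space of $\mu_{\omega'}$-polystable vector bundles on $S$.
\end{inthm}

The embedding sends $F$ to the universal extension
$$
0\longrightarrow\bigoplus_jE_j\otimes\Ext^1(F,E_j)^*
\longrightarrow\Phi(F)\longrightarrow F\longrightarrow0,
$$
where the $E_j$ are fixed bundles without nonzero subsheaves of smaller rank.
The dimension of $\Ext^1(F,E_j)$ depends on $\chi(F)$. This allows slope
semistability of $\Phi(F)$ to express Gieseker semistability of $F$, and it
also rules out bubbling. Changing stability by a functor is a familiar idea in
the projective setting; compare the Kronecker modules of
\'Alvarez-C\'onsul--King \cite{AK} and the Fourier--Mukai transforms of
Minamide--Yanagida--Yoshioka \cite{MYY}. Bundles like the $E_j$ serve in
\cite{PT,LiuShen} to construct universal families.

If $\NS(S)_\Q=0$, all slopes vanish and this method is unavailable. The surface
is then a K3 surface or a torus. We show that a nonprojective surface of
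either kind, with a prescribed chamber, recurs arbitrarily close to a
projective surface in the Kuranishi family of the latter. Its moduli space is
therefore a small deformation of a projective one, which also gives
Theorem~\ref{K3}. The recurrence adapts Verbitsky's horocycle argument
\cite[Section~3]{Ve}. Density of orbits was used to prove K\"ahlerness of
Tate--Shafarevich twists by Markman \cite{Ma} and Abasheva--Rogov \cite{AR}.

Section~\ref{prelim} collects the preliminaries. Sections~\ref{bundles}
and~\ref{extensions} treat polystable bundles and the functor $\Phi$, and
Section~\ref{embedding proof} deduces Theorem~\ref{embedding}. The recurrence
is proved in Section~\ref{recurrence section}, and the relative moduli space
to which it applies is built in Section~\ref{relative section}.
Section~\ref{final} finishes the proofs of Theorems~\ref{main} and~\ref{K3}.

\section{Preliminaries}\label{prelim}

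Complex spaces are Hausdorff. A reduced complex space is \emph{K\"ahler} if it
has an open covering with smooth strictly plurisubharmonic functions whose
differences are locally real parts of holomorphic functions. By Varouchas
\cite[Theorem~1]{Va}, it suffices to find continuous functions with these
properties.

\subsection{Semistability and walls}
A Mukai vector is a class
$v(x)=\ch(x)\sqrt{\operatorname{td}(S)}\in H^*(S,\Q)$, with $x$ in the
Grothendieck group of coherent sheaves. We fix one, $v$, with rank $r>0$, first
Chern class $\xi$, and discriminant $\Delta=c_1^2-2r\ch_2$.

For a torsion-free sheaf $F\ne0$, put
$$
p(F)=\Bigl(\frac{\omega\cdot c_1(F)}{\rk F},\ \frac{\chi(F)}{\rk F}\Bigr),
$$
and order these pairs lexicographically. The sheaf is \emph{semistable} if
$p(H)\le p(F)$ for all $0\ne H\subsetneq F$, and \emph{stable} if all these
inequalities are strict. It is enough to test saturated subsheaves. Slope
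stability is always indicated by $\mu$. Semistable sheaves with given $p$ form
an abelian category of finite length, and $\gr F$ denotes the sum of the
stable factors. The \emph{coarse moduli space} is the reduced complex space
which corepresents flat families of semistable sheaves over reduced bases, and
whose points correspond to the polystable sheaves through $F\mapsto\gr F$.

We use two additive functions which vanish on $v$:
$$
\deg x=\omega\cdot\Bigl(c_1(x)-\frac{\rk x}{r}\,\xi\Bigr),\qquad
\chi_0(x)=\chi(x)-\frac{\rk x}{r}\,\chi(v).
$$
If $F$ has rank $k$ and $H\subset F$ is saturated of rank $0<k'<k$, the class
$D_H=kc_1(H)-k'c_1(F)$ satisfies
\begin{equation}\label{discriminant}
\frac{\Delta(F)}{k}=\frac{\Delta(H)}{k'}+\frac{\Delta(F/H)}{k-k'}
-\frac{D_H^2}{kk'(k-k')}.
\end{equation}
Put $N=\max\{2,r^2\Delta/4\}$. A \emph{wall class} is a class $D\in\NS(S)$ with
$-N\le D^2<0$, and $\omega$ is \emph{$v$-generic} if it is orthogonal to no wall
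class. On a K3 surface this is the usual condition. By the Hodge index theorem,
upper bounds for $-D^2$ and $|\omega\cdot D|$ leave finitely many classes $D$,
locally uniformly in $\omega$. In particular, the walls $D^\perp$ are locally
finite in the positive cone.

\begin{lemma}\label{walls}
Let $F$ be torsion-free with Mukai vector $v$, and let $H\subset F$ be saturated.
\begin{enumerate}
\item[(i)] If $F$ is $\mu$-semistable and $\deg H=0$, then $D_H$ is a wall class
or vanishes in $H^2(S,\Q)$.
\item[(ii)] If $S$ is nonprojective, then $-N\le D_H^2\le0$. There are
$b_1,b_2>0$, independent of $F$ and $H$, such that $|\chi_0(H)|\le b_1$ and
either $\deg H=0$ or $|\deg H|\ge b_2$.
\item[(iii)] If $S$ is projective, some ample divisor defines the same semistable
sheaves with Mukai vector $v$ as $\omega$, with the same stable factors.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{discriminant}, the Bogomolov--L\"ubke inequality,
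and the Hodge index theorem.

If $S$ is nonprojective, then $\NS(S)$ is negative semidefinite and every
torsion-free sheaf has nonnegative discriminant \cite{BLP}. The three summands
on the right of \eqref{discriminant} are thus nonnegative, and so they are
bounded. This gives the bound for $D_H^2$, and hence $b_2$. The Cauchy--Schwarz
inequality in $\NS(S)$ now bounds $c_1(H)^2$ and $K_S\cdot c_1(H)$. Since
$\Delta(H)$ is bounded, Riemann--Roch gives $b_1$.

For (iii), replace $\omega$ by its orthogonal projection to $\NS(S)_\R$. This
does not change slopes. The new class has positive square and is positive on
curves, so it is ample. Choose a rational ample class $h$ on all the walls
through $\omega$, so close that the segment $[\omega,h]$ meets no other wall.
By Grothendieck's lemma \cite[Lemma~1.7.9]{HL}, the saturated subsheaves of $F$
whose slope is at least that of $F$ somewhere on the segment have finitely many
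first Chern classes. Suppose that $\mu$-semistability of $F$ changes along the
segment. Then at some point $F$ is $\mu$-semistable and has a saturated subsheaf
$H$ of equal slope, with $D_H$ not orthogonal to the whole segment. This
contradicts (i). By (i) again, a $\mu$-semistable sheaf has the same subsheaves
of equal slope at both ends, and the second entry of $p$ does not involve the
polarization.
\end{proof}

\subsection{Analytic Hilbert quotients}
Let $K$ be a compact Lie group whose complexification acts holomorphically on
a reduced Stein space $X$. The quotient $q:X\to X\git K^\C$ has the following
properties \cite{Sn,He,HHL}.
\begin{enumerate}
\item[(Q1)] Each fiber contains one closed orbit, which lies in the closure of
every orbit in the fiber. Invariant holomorphic maps on saturated open sets
factor through $q$.
\item[(Q2)] Closed invariant sets have closed images. The image of an invariant
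analytic subset is analytic, and is the quotient of that subset.
\item[(Q3)] If $q(x_i)$ converges, then suitable translates $g_ix_i$ have a
convergent subsequence.
\item[(Q4)] Let $\varrho$ be a smooth $K$-invariant strictly plurisubharmonic
exhaustion, and let $X_\varrho$ be the set of points where $\varrho$ is critical
along the orbit. Then $X_\varrho$ meets exactly the closed orbits,
$X_\varrho/K\to X\git K^\C$ is a homeomorphism, and $\varrho|_{X_\varrho}$
induces a continuous strictly plurisubharmonic function on the quotient.
\end{enumerate}
An invariant map which has this form locally on its target is called an
\emph{analytic Hilbert quotient}.

\subsection{Projective K3 and abelian surfaces}
Let $S$ be a projective K3 or abelian surface with a $v$-generic ample class.
Write $v=mv_0$ with $v_0$ primitive, and let $M$ be the moduli space.
\begin{enumerate}
\item[(P1)] Stable sheaves exist if and only if $v^2>0$, or $m=1$ and
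$v^2\ge-\chi(\cO_S)$. If $M$ is nonempty, it is irreducible and normal, with
rational singularities \cite{Y1,KLS,LS}.
\item[(P2)] If $S$ is a K3 surface and $v^2>0$, the conclusions of
Theorem~\ref{K3} hold, and the regular locus of $M$ is simply connected. For
$m=v_0^2=2$ the resolution is projective and has $b_2=24$. In all other cases
$M$ is locally factorial and terminal \cite{Y1,KLS,PR1,PR2,PR3}.
\end{enumerate}

\section{The K\"ahler structure of the moduli space of polystable bundles}
\label{bundles}

Fix a K\"ahler form on $S$, and let $\N$ be the set of isomorphism classes of
$\mu$-polystable bundles with a given Chern character. By \cite{Do,UY}, it is the
Hausdorff space of gauge classes of Hermite--Einstein connections. The charts
below are those of Buchdahl--Schumacher \cite{BS1,BS2}; a similar reduction to
finite dimensions appears in \cite{Sz}. We go through the construction because
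we need strictly plurisubharmonic potentials at the nonstable points.

Let $\mathcal A$ be the affine space of $\bar\partial$-operators on a Hermitian
bundle. Sobolev completions are understood. The unitary gauge group preserves
the form $\Omega=\sqrt{-1}\partial\bar\partial\|A-A_0\|^2$, where the norm is the
$L^2$ norm and $A_0$ is arbitrary. Its moment map $\mathfrak m(A)$ is a multiple
of the mean curvature minus the Einstein constant. We normalize Donaldson's
functional $\D(A,g)$, defined for complex gauge transformations $g$, to be the
Kempf--Ness function of $\mathfrak m$ \cite[Chapter~6]{DK}. It vanishes for
unitary $g$ and satisfies
$$
\D(A,hg)=\D(A,g)+\D(gA,h).
$$
As a function of $g$ it is critical exactly when $\mathfrak m(gA)=0$, and it then
attains its minimum $\D_{\min}(A)$.

\begin{lemma}\label{potentials}
For $A_0,A_0'\in\mathcal A$, the function
$$
\Psi(A,g)=\|gA-A_0'\|^2-\|A-A_0\|^2-\D(A,g)
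$$
is pluriharmonic. It vanishes if $A_0=A_0'$ is Hermite--Einstein and $gA_0=A_0$.
\end{lemma}

\begin{proof}
Let the unitary gauge group act on the variable $g$ from the left. The pullback
of $\Omega$ by $(A,g)\mapsto gA$ has moment map $\mathfrak m(gA)$. By the
definition of $\D$, so does $\sqrt{-1}\partial\bar\partial\D$. The closed form
$\sqrt{-1}\partial\bar\partial\Psi$ is therefore annihilated by the generators of
the action. Having type $(1,1)$, it is annihilated by all vectors in the
$g$-direction. It is thus pulled back from $\mathcal A$, and it vanishes along
$g=1$.

In the second assertion the stabilizer of $A_0$ is the complexification of the
unitary stabilizer $K$. The $K$-invariant potential $\|A-A_0\|^2$ defines a moment
map for $K$. It agrees with the one induced by $\mathfrak m$, since both vanish at
$A_0$. Their Kempf--Ness functions therefore agree.
\end{proof}

\begin{proposition}\label{N Kahler}
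The space $\N$ is a reduced K\"ahler space. Near each point it is the quotient of
the reduced Kuranishi space by the automorphism group. If $(G_t)$ is a family of
bundles over a reduced base, each an iterated extension of $\mu$-stable bundles
of equal slope, then $t\mapsto\gr G_t$ is a holomorphic map to $\N$.
\end{proposition}

\begin{proof}
\emph{The slice.} Let $A_0$ be Hermite--Einstein, with unitary stabilizer $K$.
The algebra $\mathfrak g$ of holomorphic endomorphisms consists of parallel
sections. Let $V$ be the space of harmonic endomorphism-valued $(0,1)$-forms.
Kuranishi's equation
$$
a=x-\bar\partial^*G_{\bar\partial}(a\wedge a),
$$
where $G_{\bar\partial}$ is the Green operator, is solved on a small ball
$\mathbb B\subset V$ by a power series $a(x)$ with $K^\C$-equivariant terms. Put
$A_x=A_0+a(x)$. Let $Z^\circ\subset\mathbb B$ be the analytic set where $A_x$ is
integrable, and let $G_x$ be the corresponding bundle. Kuranishi's gauge fixing
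gives a gauge transformation $g(A)$, holomorphic in $A$ near $A_0$, which carries
each integrable $A$ to some $A_x$.

Let $f:G_x\to G_y$ be holomorphic. Write $f=f_0+f_1$ with $f_0\in\mathfrak g$ and
$f_1\perp\mathfrak g$. Then $\bar\partial f_1+a(y)f-fa(x)=0$, and
$a(y)f_0-f_0a(x)$ is $\bar\partial^*$-closed. Pairing with $\bar\partial f_1$ gives
$$
\|\bar\partial f_1\|\le\bigl(\sup|a(x)|+\sup|a(y)|\bigr)\|f_1\|.
$$
For $\mathbb B$ small this forces $f_1=0$, and harmonic projection gives $yf=fx$.
Hence
\begin{equation}\label{orbits}
G_x\simeq G_y\quad\Longleftrightarrow\quad y\in K^\C x.
\end{equation}
In particular, $Z=K^\C Z^\circ$ is analytic in the saturated open set
$K^\C\mathbb B$. Let $U$ be a small neighborhood of $q(0)$ in $q(Z)$.

\emph{The potential.} On Hermitian endomorphisms $\sigma\perp\mathfrak g$, the
Hessian of $\D(A_0,e^\sigma)$ at zero is a positive multiple of the Laplacian. The
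implicit function theorem gives a unique small critical point $\sigma(x)$ of
$\sigma\mapsto\D(A_x,e^\sigma)$ on this space, smooth and $K$-equivariant in $x$.
Since $\bar\partial^*a(x)=0$, both $\mathfrak m(A_x)$ and $\sigma(x)$ are
$O(|x|^2)$. Therefore
$$
\varrho(x)=\|a(x)\|^2+\D(A_x,e^{\sigma(x)})=|x|^2+O(|x|^3).
$$
Cutting off the error term outside a small ball extends the germ of $\varrho$ to
a $K$-invariant strictly plurisubharmonic exhaustion of $V$. By (Q4), it induces a
continuous strictly plurisubharmonic function $\varphi$ on $U$.

For Hermitian $\zeta\in\mathfrak g$, Lemma~\ref{potentials} gives
$$
\varrho(e^{t\zeta}x)=\|a(x)\|^2+
\D\bigl(A_x,e^{\sigma(e^{t\zeta}x)}e^{t\zeta}\bigr).
$$
The pairs $(\sigma,\zeta)$ are local coordinates on the complex gauge group
modulo the unitary one, through $e^\sigma e^\zeta$. Thus, for small
$x\in V_\varrho$, the functional $\D(A_x,\cdot)$ is critical at $e^{\sigma(x)}$
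in every direction. If also $x\in Z^\circ$, then $e^{\sigma(x)}A_x$ is
Hermite--Einstein. Closed orbits over $U$ consequently represent polystable
bundles, and for $x\in Z^\circ$ on such an orbit,
\begin{equation}\label{phi}
\varphi(q(x))=\|A_x-A_0\|^2+\D_{\min}(A_x).
\end{equation}
Indeed, this holds on $V_\varrho$, and the right side is constant on orbits by
Lemma~\ref{potentials}.

\emph{The charts.} By (Q4) and \eqref{orbits}, the resulting map $U\to\N$ is
continuous and injective. It sends $q(x)$ to $\gr G_x$. To see this, use the
Hilbert--Mumford criterion to move $x$ to the closed orbit by a one-parameter
subgroup compatible with $K$. Its weight filtration consists of subbundles of
$G_x$ of equal slope, and the limit is the associated graded bundle. In
particular, $G_x$ is polystable only if the orbit of $x$ is closed. By gauge
fixing, every neighborhood of $q(0)$ maps onto a neighborhood of $[A_0]$. After
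shrinking, $U\to\N$ is therefore an open embedding.

Suppose that a second chart, marked by primes, contains $[A_0]$. Gauge fixing
gives local holomorphic maps between the two Kuranishi spaces, in both
directions, which preserve isomorphism classes. By \eqref{orbits}, (Q1) and (Q2),
they descend to the quotients, so the charts are compatible. In one direction we
have $g_xA_x=A'_{x'}$ for small $x\in Z^\circ$, with $g_x$ holomorphic near
$0\in V$. For points with closed orbit, \eqref{phi} gives
$$
(\varphi'-\varphi)(q(x))=\Psi(A_x,g_x)=\operatorname{Re}f(x),
$$
where $f$ is holomorphic near $0\in V$. Averaging $f$ over $K$ preserves this
identity, and the average descends to $U$. Thus the functions $\varphi$ define a
K\"ahler structure.

Finally, a family $(G_t)$ is locally given by a holomorphic map to $\mathcal A$
\cite{Mi}. Scaling the extension forms of one member is a complex gauge
transformation, and it moves that member arbitrarily close to its graded bundle.
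Gauge fixing then gives a holomorphic map from a neighborhood in the base to
$Z^\circ$. Its composite with $q$ is $t\mapsto\gr G_t$.
\end{proof}

\section{Universal extensions by irreducible bundles}\label{extensions}

In this section and the next, $S$ is nonprojective and $\NS(S)_\Q\ne0$. We may
assume that some semistable sheaf has Mukai vector $v$. A bundle is
\emph{irreducible} if it has no nonzero coherent subsheaf of smaller rank; it is
then $\mu$-stable for every K\"ahler class. On a nonprojective compact K\"ahler
surface, irreducible bundles of given rank and given first Chern class in
$\NS(S)$ exist for all sufficiently large values of $c_2$
\cite[Proposition~2.3]{PT}.

Given bundles $E_1,\dots,E_n$ of rank $s$ and a number $\delta>0$, define additive
functions
$$
w_j(x)=-\chi(x,E_j),\qquad w=\sum_jw_j,\qquad
\theta=\deg+ns\delta\chi_0,\qquad \nu=\theta+\delta w.
$$

\begin{lemma}\label{choice}
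There are pairwise nonisomorphic irreducible bundles $E_1,\dots,E_n$, of equal
rank $s>r$ and equal first Chern class $\zeta$, a number $\delta>0$, and a K\"ahler
class $\omega'$ with the following properties.
\begin{enumerate}
\item[(i)] $\nu(x)=\omega'\cdot c_1(x)-\mu'\rk x$ for a constant $\mu'$, and
$\nu(E_j)=-\delta$ for all $j$.
\item[(ii)] If $F$ is torsion-free with Mukai vector $v$ and $0\ne H\subset F$ is
saturated, then $\theta(H)$ has the sign of $p(H)-p(F)$.
\item[(iii)] $\delta w(v)<\omega'\cdot C$ for every nonzero effective divisor $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=\chi(\cO_S)-\chi(v)/r$. By Riemann--Roch,
$$
w_j(x)+s\chi_0(x)=c_1(x)\cdot(\zeta-sK_S)-\bigl(\chi(E_j)-s\beta\bigr)\rk x.
$$
Hence $\nu$ has the required form, with $\omega'=\omega+n\delta(\zeta-sK_S)$. The
conditions $\nu(E_j)=-\delta$ reduce to the single equation
\begin{equation}\label{balance}
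\deg E_1+\delta\kappa=0,\qquad
\kappa=1+n\zeta\cdot(\zeta-sK_S)+ns^2\beta-s\sum_j\chi(E_j).
\end{equation}
Choose $\epsilon>0$ such that all curves on $S$ have $\omega$-volume at least
$2\epsilon$. If $n,s,\zeta$ are fixed and $\delta$ is small, then
$\omega'-\omega/2$ is K\"ahler, and (ii) follows from Lemma~\ref{walls}(ii). It
remains to solve \eqref{balance} with $n,s,\zeta$ fixed, $\delta$ arbitrarily
small, and $\delta w(v)<\epsilon$.

Suppose first that $\omega\cdot c<0$ for some $c\in\NS(S)$. Take $n=1$, $s=lr$ and
$\zeta=l\xi+c$, where $l\ge2$ and $|\omega\cdot c|/l<\epsilon$. Then
$\deg E_1=\omega\cdot c$. As $\chi(E_1)\to-\infty$,
$$
\kappa=-s\chi(E_1)+O(1),\qquad w(v)=-r\chi(E_1)+O(1).
$$
The solution $\delta=|\omega\cdot c|/\kappa$ tends to zero, and $\delta w(v)$ tends
to $|\omega\cdot c|/l$.

Otherwise $\omega\perp\NS(S)$, and there is $c\in\NS(S)$ with $c^2=-b<0$. Now
$\deg E_1=0$, so every $\delta$ solves \eqref{balance} once $\kappa=0$. Take
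$$
n=3r,\qquad s=nb-1,\qquad \zeta=lc,\qquad l\equiv1\pmod s.
$$
Then $n\beta$ is an integer, and $1+n\zeta^2=1-(s+1)l^2$ is divisible by $s$. The
equation $\kappa=0$ therefore prescribes an integral value for
$\sum_j\chi(E_j)$. We can split this value into distinct integers
$\chi(E_j)=-bl^2/s+O(l)$. The corresponding discriminants are $bl^2+O(l)$. For
large $l$, irreducible bundles with these invariants exist: tensor those of first
Chern class $c$ by a line bundle of class $(l-1)c/s$.
\end{proof}

Fix these data. From now on in this section, slopes are taken with respect to
$\omega'$. Let $H$ be torsion-free of rank at most $r$. Irreducibility and Serre
duality give
\begin{equation}\label{vanishing}
\Hom(H,E_j)=\Hom(E_j,H)=\Ext^2(H,E_j)=0.
\end{equation}
Thus $W_j(H)=\Ext^1(H,E_j)^*$ has dimension $w_j(H)$, and $W_j$ preserves short
exact sequences of such sheaves. The identity maps of the $W_j(H)$ define an
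extension
$$
0\longrightarrow\bigoplus_jE_j\otimes W_j(H)\longrightarrow\Phi(H)
\longrightarrow H\longrightarrow0.
$$
By \eqref{vanishing}, $\Phi$ is a functor, and it preserves the same exact
sequences. Lemma~\ref{choice}(i) gives
\begin{equation}\label{nu Phi}
\nu(\Phi(H))=\nu(H)-\delta w(H)=\theta(H).
\end{equation}
In particular, $\mu'$ is the slope of $v'=v+\sum_jw_j(v)v(E_j)$.

We shall twice need the saturated subsheaves $\E'$ of a bundle
$\E=\bigoplus_jE_j\otimes W_j$. Filter $\E$ with factors among the $E_j$. Each
induced factor of $\E'$ is zero or has full rank. Hence, for an integer $k\ge0$ and
an effective divisor $C_1$, possibly zero,
\begin{equation}\label{subsheaves}
\rk\E'=ks,\qquad \nu(\E')=-k\delta-\omega'\cdot C_1.
\end{equation}
If $C_1=0$, then $\E'$ has the slope of the $\mu$-polystable bundle $\E$. In that
case $\E'=\bigoplus_jE_j\otimes W_j'$ for subspaces $W_j'\subset W_j$.

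\begin{proposition}\label{recognition}
Let $G$ be a $\mu$-semistable bundle with $v(G)=v'+(0,0,\ell)$, where $\ell\ge0$.
Suppose that $\dim\Hom(E_j,G)\ge w_j(v)$ for all $j$. Then $\ell=0$, these
inequalities are equalities, and the evaluation map
$$
\bigoplus_jE_j\otimes\Hom(E_j,G)\longrightarrow G
$$
is injective. Its cokernel $F$ is Gieseker $\omega$-semistable with Mukai vector
$v$, and $G\simeq\Phi(F)$.
\end{proposition}

\begin{proof}
Choose subspaces $W_j\subset\Hom(E_j,G)$ of dimension $w_j(v)$. Let $\E'$ be the
kernel of $\E=\bigoplus_jE_j\otimes W_j\to G$, and let $I$ be the saturation of the
image. By \eqref{subsheaves} and semistability,
$$
0\ge\nu(I)=-\delta w(v)+k\delta+\omega'\cdot(C_1+C_2),
$$
where the effective divisor $C_2$ accounts for the saturation.
Lemma~\ref{choice}(iii) forces $C_1=C_2=0$. Then
$\E'=\bigoplus_jE_j\otimes W_j'$, and $W_j'=0$ because $W_j$ is a subspace of
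$\Hom(E_j,G)$. Moreover, $I/\E$ has finite length and $\E$ is locally free, so
$I=\E$. Thus $F=G/\E$ is torsion-free, with Mukai vector $v+(0,0,\ell)$.

Since $\nu(E_j)<0=\nu(G)$, we have $\Hom(G,E_j)=0$. The connecting map
$$
W_j^*=\Hom(\E,E_j)\longrightarrow\Ext^1(F,E_j)
$$
is therefore injective. Its source has dimension $w_j(v)$, and its target has
dimension $w_j(v)-s\ell$. Hence $\ell=0$, the map is bijective, and
$G\simeq\Phi(F)$. By \eqref{vanishing}, $W_j=\Hom(E_j,G)$.

A saturated subsheaf $H\subset F$ gives $\Phi(H)\subset G$. So $\theta(H)\le0$ by
\eqref{nu Phi}, and $F$ is semistable by Lemma~\ref{choice}(ii).
\end{proof}

\begin{proposition}\label{stability}
If $F$ is Gieseker $\omega$-semistable with Mukai vector $v$, then $\Phi(F)$ is a
$\mu$-semistable bundle. Its $\mu$-stable factors are locally free, and they are
the images under $\Phi$ of the stable factors of $F$.
\end{proposition}

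\begin{proof}
Put $G=\Phi(F)$ and $\E=\bigoplus_jE_j\otimes W_j(F)$. Let $G'\subset G$ be
saturated with $\nu(G')\ge0$. Put $\E'=G'\cap\E$, let $H'$ be the image of $G'$ in
$F$, and let $H$ be its saturation. By \eqref{subsheaves},
\begin{equation}\label{test}
\nu(G')=\theta(H)+\delta\bigl(w(H)-k\bigr)-\omega'\cdot(C_1+C_2),
\end{equation}
where $C_2$ is the divisor of $H/H'$. Here $\theta(H)\le0$ and $w(H)\le w(v)$.
Lemma~\ref{choice}(iii) again gives $C_1=C_2=0$. Thus
$\E'=\bigoplus_jE_j\otimes W_j'$, and $H/H'$ has finite length.

The subsheaf $G'/\E'$ splits the extension
$0\to\E/\E'\to G/\E'\to F\to0$ over $H'$. Since $\Ext^1(H/H',E_j)=0$, the extension
also splits over $H$. Its class over $H$ is given by the composites
$$
W_j(H)\longrightarrow W_j(F)\longrightarrow W_j(F)/W_j'.
$$
Hence $W_j(H)\subset W_j'$ and $k\ge w(H)$. Now \eqref{test} gives
$\nu(G')=\theta(H)=0$ and $k=w(H)$. So $G$ is $\mu$-semistable.
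Proposition~\ref{recognition}, applied to $G^{**}$, shows that $G$ is locally free.

Apply this to $\gr F=\bigoplus F_i$. Each $\Phi(F_i)$ is a direct summand of
$\Phi(\gr F)$, so it is a $\mu$-semistable bundle of slope $\mu'$. If
$G'\subset\Phi(F_i)$ is saturated of the same slope, then $H\subset F_i$ and
$\theta(H)=0$. Thus $H$ is zero or $F_i$. Since $k=w(H)$, the sheaf $G'$ is zero or
$\Phi(F_i)$. Exactness of $\Phi$ completes the proof.
\end{proof}

\section{Proof of the embedding theorem}\label{embedding proof}

\begin{proof}[Proof of Theorem~\ref{embedding}]
Let $\N$ be the space of $\mu_{\omega'}$-polystable bundles with Mukai vector $v'$,
and put
$$
M=\{G\in\N:\ \dim\Hom(E_j,G)\ge w_j(v)\text{ for all }j\}.
$$
In each Kuranishi space these inequalities define an invariant analytic subset
$Z'$. By (Q2), $M$ is an analytic subset of $\N$, locally equal to $Z'\git K^\C$. By
Propositions~\ref{recognition} and~\ref{stability}, its points correspond to the
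polystable sheaves with Mukai vector $v$.

The construction works in families. By \eqref{vanishing} and base change
\cite{BPS}, the spaces $W_j(F_t)$ of a flat family of semistable sheaves form vector
bundles. The $\Phi(F_t)$ therefore form a family of bundles, and
Proposition~\ref{N Kahler} gives a holomorphic classifying map to $M$. Conversely,
the spaces $\Hom(E_j,G_x)$ have constant dimension on $Z'$, so they form vector
bundles by Grauert's theorem. The evaluation map is injective on each fiber, and its
cokernel is a flat family of semistable sheaves. Any natural transformation from the
moduli functor to a complex space thus gives invariant holomorphic maps on the sets
$Z'$, which descend to $M$ by (Q1). Hence $M=M_v(S,\omega)$.

It remains to prove compactness. Give a sequence $G_i\in M$ its Hermite--Einstein
connections. By Uhlenbeck's compactness and removable singularity theorems
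\cite[Section~4.4]{DK}, a subsequence converges smoothly, up to gauge and outside a
finite set $\Sigma$, to a Hermite--Einstein connection on a bundle $G_\infty$ over
$S$. We have $v(G_\infty)=v'+(0,0,\ell)$ with $\ell\ge0$, and $\Sigma$ is empty if
$\ell=0$.

Fix metrics on the $E_j$. The Bochner formula for a holomorphic map $f:E_j\to G_i$
involves only the mean curvatures, which are bounded independently of $i$. The mean
value inequality therefore gives
$$
\sup_S|f|\le C\|f\|_{L^2}
$$
with $C$ independent of $i$. After passing to a subsequence, orthonormal bases of
$\Hom(E_j,G_i)$ converge smoothly outside $\Sigma$. The uniform bound shows that the
limits are still orthonormal, and they extend across $\Sigma$ by Hartogs' theorem.
Thus $\dim\Hom(E_j,G_\infty)\ge w_j(v)$. Proposition~\ref{recognition} gives
$\ell=0$, so the subsequence converges in $M$.
\end{proof}

\section{Recurrence of a nonprojective K3 surface or torus}
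\label{recurrence section}

In this section and the next, $S$ is a nonprojective K3 surface or two-dimensional
torus, and $\omega$ is $v$-generic. The lattice $\Lambda=H^2(S,\Z)$ has signature
$(3,19)$ or $(3,3)$. Let $P\subset\Lambda_\R$ be the oriented period plane, and put
$Q=P\cap\Lambda_\Q$. Since $S$ is nonprojective, $\dim Q\le1$. Note that
$\xi\perp Q$.

Let $\mathcal C$ be the set of classes in the positive cone which have the same sign
as $\omega$ on every wall class. This is an open cone of K\"ahler classes. By
Lemma~\ref{walls}(ii), all of them define the same stability for sheaves with Mukai
vector $v$, because an isotropic class has constant sign on the positive cone.

Call a positive plane $P'$ \emph{special} if $P'^\perp\cap\Lambda_\Q$ is spanned by a
class $\xi'\in\xi+r\Lambda$ with $\xi'^2>0$. Special planes are dense among the
positive planes containing $Q$. Indeed, given such a plane, approximate a positive
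ray orthogonal to it by the ray of some $\xi'\in\xi+r(\Lambda\cap Q^\perp)$. Then
choose a very general nearby plane containing $Q$ and orthogonal to $\xi'$. The same
argument, with $Q$ omitted, gives density among all positive planes.

Choose a special plane $P_0\supset Q$, with class $\xi_0$. Orient it so that
$(P_0,\xi_0)$ and $(P,\omega)$ give the same orientation to positive three-spaces.
By surjectivity of the period map, it is the period of a marked projective surface
$S_0$, of the same kind as $S$, on which $\xi_0$ is ample. Let $\mathcal S\to B$ be
the Kuranishi family of $S_0$, with periods $P_t$, and let $\omega_t$ be the
orthogonal projection of $\xi_0$ to $P_t^\perp$. We call $t$ special if $P_t$ is, and
put
$$
B_Q=\{t\in B:Q\subset P_t\}.
$$
Only finitely many $D\in\Lambda$ with $-N\le D^2<0$ are orthogonal to a member of a
given compact set of positive three-spaces. None is orthogonal to
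$P_0\oplus\R\xi_0$. After shrinking $B$, every $\omega_t$ is therefore a $v$-generic
K\"ahler class.

\begin{proposition}\label{recurrence}
For every $t\in B_Q$ there are points $t_i\to t$ and isomorphisms
$S\simeq S_{t_i}$ which induce the identity on $\Lambda/r\Lambda$ and identify
$\omega_{t_i}$ with a class in $\mathcal C$.
\end{proposition}

\begin{proof}
Since $\NS(S)$ is negative semidefinite, it is orthogonal to a nonzero vector $y$ in
the closure of the positive cone. The open cone $\mathcal C'=\mathcal C+\R y$ in
$P^\perp$ meets the positive cone exactly in $\mathcal C$. It contains nonzero
boundary vectors of the positive cone: start at a point of $\mathcal C$ not
proportional to $y$, and move in the direction $-y$.

Identify $\mathfrak{so}(\Lambda_\R)$ with $\bigwedge^2\Lambda_\R$. Consider the pairs
$(\eta,e)$ in $P^\perp$ with $\eta$ a nonzero boundary vector and $e\perp\eta$. They
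form a connected real-analytic manifold, and the nilpotent elements $\eta\wedge e$
span $\mathfrak h=\mathfrak{so}(P^\perp)$. There are only countably many rational
subspaces. We may therefore choose a pair with $\eta\in\mathcal C'$ such that every
rational subspace containing $\eta\wedge e$ contains $\mathfrak h$. The group
$u_s=\exp(s\,\eta\wedge e)$ fixes $\eta$ and every vector of $P$.

Let $L$ be the identity component of the real points of the smallest algebraic
$\Q$-subgroup containing $\{u_s\}$. Its Lie algebra $\mathfrak l$ contains
$\mathfrak h$. The decomposition of $\mathfrak h$-modules
$$
\mathfrak{so}(\Lambda_\R)=\mathfrak h\oplus(P\otimes P^\perp)\oplus\mathfrak{so}(P)
$$
shows that $\mathfrak l$ is $\mathfrak h$, or $\mathfrak h\oplus\mathfrak{so}(P)$, or
$\mathfrak{so}(x^\perp)$ with $0\ne x\in P$, or the whole algebra
\cite[Section~2.1]{Ve}. Since $\mathfrak l$ is rational, the first two cases would make
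$P$ rational. In the third, $\R x=Q_\R$. Thus $L\supset SO^0(Q^\perp)$.

For a K3 surface, let $\Gamma$ be the group of isometries of $\Lambda$ in
$SO^0(\Lambda_\R)$ which are trivial modulo $r$. For a torus, let it be the image of
the congruence subgroup of level $r$ in $SL(H^1(S,\Z))$. In both cases $\Gamma$ is an
arithmetic lattice. By Ratner's theorem \cite{Ra}, together with
\cite[Proposition~3.2]{Sh}, the closure of $\Gamma\{u_s\}$ is $\Gamma L$.

Consider the horosphere
$\{\alpha\in P^\perp:\alpha^2=1,\ \alpha\cdot\eta=\epsilon\}$. It is invariant under
$u_s$, and its rays tend uniformly to the ray of $\eta$ as $\epsilon\downarrow0$. For
small $\epsilon$ it therefore lies in $\mathcal C$. Fix a point $\alpha$ on it. Some
$g\in SO^0(Q^\perp)$ carries $(P,\alpha)$ to $(P_t,\omega_t/|\omega_t|)$. Write
$g=\lim\gamma_iu_{s_i}$ with $\gamma_i\in\Gamma$. Then
$$
\gamma_iP=P_{t_i},\qquad t_i\longrightarrow t,\qquad
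\gamma_iu_{s_i}\alpha\longrightarrow\omega_t/|\omega_t|.
$$
By the finiteness noted before the proposition, no wall separates
$\gamma_iu_{s_i}\alpha$ from $\omega_{t_i}$ for large $i$. Hence
$\gamma_i^{-1}\omega_{t_i}\in\mathcal C$. The Torelli theorem realizes $\gamma_i$ by an
isomorphism; for a torus, use its lift to $SL(H^1(S,\Z))$.
\end{proof}

\section{The relative moduli space near a projective surface}
\label{relative section}

The class $\xi_0$ does not stay algebraic over $B$, so we use twisted sheaves, as in
\cite{PT,Y2}. Let $L_0$ be a line bundle on $S_0$ of class $\xi_0$. Taking $r$th roots
of its transition functions defines a line bundle $L_0^{-1/r}$, twisted by a cocycle
of $r$th roots of unity. This cocycle is locally constant, so it extends to
$\mathcal S$. All sheaves in this section are twisted by it.

Since the cocycle is locally constant, these sheaves have Chern characters, which lie
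in $e^{-\xi/r}H^{2*}(S,\Z)$. The Bogomolov inequality still holds: a $\mu$-stable sheaf
is simple, so $\chi(F,F)\le\chi(\cO_S)$ and $\Delta(F)\ge0$ by Riemann--Roch. The
semistable case follows from \eqref{discriminant}.

Let $\U$ be the finite set of characters $(k,0,-e)$ in this lattice with $0<k\le r$
and $0\le e\le\Delta/2r$. On $S_t$ we define stability by
$p=(\omega_t\cdot c_1/\rk,\ \ch_2/\rk)$. Genericity and \eqref{discriminant} give the
following fact.
\begin{enumerate}
\item[(G)] If $F$ is $\mu$-semistable with character in $\U$, then every nonzero
saturated subsheaf of slope zero has character in $\U$. So does its quotient, if
nonzero.
\end{enumerate}
Suppose that $S_t$ has a line bundle $L'$ of class congruent to $\xi$ modulo $r$. Then
tensoring with $L'^{1/r}$ identifies twisted sheaves on $S_t$ with ordinary sheaves. By
(G), it respects stability and semistability for characters in $\U$. This applies at
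special points and at the points $t_i$ of Proposition~\ref{recurrence}. For a fixed
character in $\U$, the square and divisibility of the resulting Mukai vector do not
depend on $t$ or $L'$.

Openness of semistability for ordinary sheaves is treated in \cite{To2}. We argue
directly, starting with slopes.

\begin{lemma}\label{limit subsheaves}
Let $\F$ be a flat family of torsion-free sheaves, parametrized by a complex space over
$B$. Let $x_i\to x$ lie over $t_i\to t$, and let $H_i\subset F_{x_i}$ have rank $k>0$ and
$\omega_{t_i}\cdot c_1(H_i)\ge0$. After passing to a subsequence, $c_1(H_i)=\lambda$ is
constant, and $F_x$ has a saturated subsheaf of rank $k$ and first Chern class
$\lambda+[C]$, with $C$ effective or zero.
\end{lemma}

\begin{proof}
Choose finitely many relative coordinate balls $V_j''\Subset V_j'\Subset V_j$ such that
the $V_j''$ cover the fiber over $x$. We may assume that on $V_j$ the twisting is trivial
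and the dual of $\bigwedge^k\F$ has finitely many generators. These define maps
$\phi_j:\bigwedge^k\F\to\cO^{n_j}$, which are inclusions of subbundles where $\F$ is
locally free. They satisfy $|\phi_j|\le C_0|\phi_l|$ on $V_j'\cap V_l'$.

For a local generator $e$ of $\det H_i$, the vector $\phi_j(e)$ is defined outside a
finite set and extends holomorphically. Choose smooth functions $\beta_j$ which vanish on
$V_j''$ and are less than $-2\log C_0$ near $\partial V_j'$. Then
$$
T_i=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial
\max_j\bigl(\log|\phi_j(e)|^2+\beta_j\bigr)
$$
is a closed current of class $-c_1(H_i)$, the maximum being over the balls $V_j'$ that
contain the point. Represent the $\omega_t$ by smoothly varying K\"ahler forms. For a
constant $C_1$ independent of $i$, the currents $T_i+C_1\omega_{t_i}$ are positive, and
their masses are at most $C_1\omega_{t_i}^2$. The classes $c_1(H_i)\in\frac1r\Lambda$ are
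thus bounded, and we may assume that they equal $\lambda$.

Give $\det H_i$ a metric with harmonic curvature. These curvature forms converge, so
there are holomorphic frames $e_{ij}$ near $\overline{V_j'}$ whose norms are uniformly
bounded above and below. By Montel's theorem, a subsequence of the transition functions
converges and defines a twisted line bundle $L$ of class $\lambda$ on $S_t$. Rescale the
map $\det H_i\to(\bigwedge^kF_{x_i})^{**}$ so that
$\max_j\sup_{V_j'}|\phi_j(e_{ij})|=1$. Comparison on overlaps bounds the same maximum over
the $V_j''$ away from zero. Montel's and Hartogs' theorems now give a nonzero map
$L\to\bigwedge^kF_x^{**}$ with decomposable values. It defines a saturated subsheaf
$H\subset F_x$ of rank $k$, and it factors through $\det H$.
\end{proof}

By (G), if $F_x$ is $\mu$-semistable with character in $\U$, then $\lambda=0$. Hence
$\mu$-semistability is open for these characters.

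On $S_0$ choose an ordinary $\mu$-stable bundle of rank $2r$, determinant $L_0^2$, and
large $c_2$ \cite[Theorem~5.2.5]{HL}. Its traceless endomorphism bundle has no $H^2$, so
its projectivization extends over a smaller $B$. Lifting the transition functions to
$SL_{2r}$ gives a twisted bundle $\mathcal E$ on $\mathcal S$ with $c_1=0$. By
Lemma~\ref{limit subsheaves}, we may assume that every $E_t$ is $\mu$-stable. There are no
nonzero maps in either direction between $E_t$ and a semistable sheaf $F$ with character
in $\U$. Thus
$$
W(F)=\Ext^1(E_t,F)
$$
is exact on these sheaves and commutes with base change. For $c_2(E_t)$ large, $W(F)\ne0$
for all of them. Consequently $W$ is faithful on semistable sheaves with a common $p$.

On $\mathbb P(\mathcal E)$, twisted sheaves correspond to ordinary sheaves satisfying an
open condition \cite[Section~1]{Y2}. They therefore have semiuniversal deformations over
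$B$, versality is open \cite{ST,Bi}, and homomorphisms between flat families are
represented by a linear space \cite{Fl}. For a simple torsion-free sheaf $F$ with $c_1=0$,
the deformation space is smooth over $B$, by Mukai's argument \cite{Mu,BF}. Indeed, the
trace is injective on $\Ext^2(F,F)$. It sends an obstruction to a multiple of the
obstruction for the line bundle $\det(F\otimes E_t^\vee)$, which is topologically trivial
and so unobstructed.

Fix $u\in\U$, and suppose for the moment that semistability is open for $u$. Consider
triples $(t,F,\iota)$, where $F$ is semistable on $S_t$ with character $u$ and
$\iota:W(F)\to\C^d$ is an isomorphism. By faithfulness, the linear space $\Hom(F,F')$ is a
closed subspace of $\Hom(W(F),W(F'))$ in any family. Hence triples have no nontrivial
automorphisms, and two families of triples are isomorphic over a closed subspace of the
base. Their local universal deformations therefore glue to a Hausdorff complex space. Let
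$R$ be its reduction. The group $\GL_d$ acts on $R$ through $\iota$. The orbits are the
isomorphism classes of sheaves on the fibers, and scalars act trivially.

\begin{lemma}\label{paths}
For every compact $C\subset R$ there is a compact $C'\subset R$ with the following
property. If $y$ and $gy$ lie in $C$, there is a path $g_s$ from $1$ to $g$ in $\GL_d$ such
that $g_sy\in C'$ for all $s$.
\end{lemma}

\begin{proof}
Over $R\times_BR$, the space $\mathbb P(\C\oplus\Hom(F,F'))$ is proper. Let $Y$ be the
reduced closure of its open part $\{[\lambda:f]:\lambda\ne0\}$. Over this open part, the
cokernel of $(\lambda,f):\F(-1)\to\F\oplus\F'$ is flat. By Hironaka's flattening theorem
\cite{Hi}, after a proper modification of $Y$ the graphs extend to a flat family of
subsheaves $H\subset F\oplus F'$ with flat quotient. Every member has character $u$. Both
it and its quotient are thus semistable, and the spaces $W(H)$ form a subbundle of the
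trivial bundle $\C^d\oplus\C^d$.

The bundle of unitary frames of $W(H)$ is proper over $R\times_BR$ and maps continuously to
$R$. Let $C'$ be the image of its part over $C\times_BC$. It is compact and
$U(d)$-invariant. If $y,gy\in C$, there is an isomorphism $f$ of the underlying sheaves with
$W(f)=g$. For $\lambda>0$, its graph has $W(H)=\{(\lambda z,gz):z\in\C^d\}$, on which
$(\lambda^2+g^*g)^{1/2}z$ is a unitary coordinate system. Hence
$$
\bigl((1-s)+s\,g^*g\bigr)^{1/2}y\in C'\qquad(0\le s\le1).
$$
By the polar decomposition of $g$, a path in $U(d)$ completes the required path.
\end{proof}

\begin{proposition}\label{relative}
After shrinking $B$, the following holds for every $u\in\U$. Stability and semistability
are open for $u$, and $R$ has an analytic Hilbert quotient $\M$ which is proper over $B$.
The reduced fiber of $\M$ at $t$ is the coarse moduli space of semistable sheaves on $S_t$
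with character $u$.
\end{proposition}

\begin{proof}
We use induction on the rank. By (Q3), the assertion for smaller ranks has this
consequence: a sequence of semistable sheaves of smaller rank, with characters in $\U$ and
lying over $t_i\to t$, has a subsequence which converges in a flat family to a semistable
sheaf on $S_t$.

\emph{Openness.} Let $F_i\to F$ in a flat family with character $u$. Suppose that $F$ is
semistable and the $F_i$ are not. For large $i$ the $F_i$ are torsion-free and
$\mu$-semistable. Among their nonzero proper saturated subsheaves of slope zero, choose
$H_i$ with largest $p$, and then with smallest rank. This is possible by (G). The sheaf
$H_i$ is stable, and $p(H_i)>p(F)$. A subsequence converges to a semistable sheaf $H$ with
$p(H)>p(F)$. Semicontinuity gives $\Hom(H,F)\ne0$, a contradiction. For stability, argue in
the same way with $p(H_i)\ge p(F)$ and $\rk H<\rk F$. In particular, $R$ is defined.

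\emph{Local models.} Over a special point, the reduced fiber of $R$ is algebraic, and its
good quotient is the projective moduli space. This follows from the Quot scheme
construction, since the bundle of frames of $W$ is affine over the semistable part of the
Quot scheme. Write $R_0\to M_0$ for this quotient over $0$.

Let $y\in R_0$ represent a polystable sheaf, with stabilizer $K^\C$. Embed the germ $(R,y)$
in its tangent space $K$-equivariantly, and cut it by an invariant complement to the tangent
space of the orbit. Invariant balls in a representation are orbit convex. The resulting
transversal therefore extends to a Stein $K^\C$-space $\Sigma$ with an equivariant map to
$R$ \cite[Section~3]{He}. After shrinking, we obtain an equivariant local isomorphism
$$
\psi:X=\GL_d\times^{K^\C}\Sigma\longrightarrow R.
$$
Let $q:X\to U$ be the quotient. By the analytic form of Luna's fundamental lemma
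\cite{Sn}, applied to the central fibers, we may assume that $U_0$ is an open subset of
$M_0$ and that $\psi$ maps $X_0$ bijectively onto its preimage in $R_0$.

We claim that
\begin{equation}\label{lifting}
x_i\to x\in X_0\ \text{ and }\ g_i\psi(x_i)\text{ converges in }R
\quad\Longrightarrow\quad g_ix_i\text{ converges in }X.
\end{equation}
By Lemma~\ref{paths}, there are paths $g_{i,s}\psi(x_i)$ from $\psi(x_i)$ to
$g_i\psi(x_i)$ inside one compact set $C'$. The set $C''=C'\cap\psi(q^{-1}(q(x)))$ is
compact, since the second factor is a fiber of $R_0\to M_0$. The inverse of $\psi|_{X_0}$ on
$C''$ extends to a section $\tau$ of $\psi$ near $\overline O$, for some relatively compact
neighborhood $O$ of $C''$. For large $i$ we have $\tau\psi(x_i)=x_i$. As long as the $i$th
path stays in $\overline O$, uniqueness of lifts gives
$$
\tau\bigl(g_{i,s}\psi(x_i)\bigr)=g_{i,s}x_i.
$$
If infinitely many paths met $\partial O$, their first points of contact would accumulate at
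some $y'\in C'\cap\partial O$ with $q\tau(y')=q(x)$. Then $y'\in C''\subset O$, which is
absurd. Thus $g_ix_i=\tau(g_i\psi(x_i))$ for large $i$, proving \eqref{lifting}.

It follows that $\psi$ is injective after shrinking $U$. Otherwise there are $x_i\ne x_i'$
with $\psi(x_i)=\psi(x_i')$, whose images in $U$ tend to the base point. By (Q3), we may
assume that $x_i$ and some translates $g_ix_i'$ converge to points of $X_0$. By
\eqref{lifting}, $g_ix_i$ also converges. Its limit is that of $g_ix_i'$, since $\psi$ is
injective on $X_0$. This contradicts local injectivity.

\emph{Gluing.} We now have invariant open sets $R_j\subset R$ with quotients
$q_j:R_j\to U_j$. Choose finitely many, with open sets $U_j'\Subset U_j$ covering $M_0$, and
put $R_j'=q_j^{-1}(U_j')$. By (Q2), the set
\begin{equation}\label{bad}
\overline{q_j(R_j'\cap R_l')}\ \cap\ q_j(R_j\setminus R_l)
\end{equation}
is compact. It misses the central fiber. Indeed, let $y_i\in R_j'\cap R_l'$ with
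$q_j(y_i)\to a\in M_0$. By (Q3), we may assume that $y_i$ converges in $R_l$ and that
$g_iy_i$ converges in $R_j$ to a point over $a$. That point lies in $R_l$ by
\eqref{lifting}. Since $R_l\cap R_0$ is saturated, the whole fiber over $a$ lies in $R_l$.

Shrink $B$ until all the sets \eqref{bad} are empty. A fiber of $q_j$ which meets
$R_j'\cap R_l'$ then lies in $R_l$, and $q_l$ is constant on it by (Q1). So $R_j'\cap R_l'$
is saturated for both quotients, and the $U_j'$ glue. The result is Hausdorff. To see this,
suppose that $q_j(y_i)\to a\in U_j'$ and $q_l(y_i)\to a'\in U_l'$, with
$y_i\in R_j'\cap R_l'$. Since \eqref{bad} is empty, $q_l$ factors through $q_j$ over a
neighborhood of $a$, and the induced map sends $a$ to $a'$. These two points are therefore
identified.

The central fiber $M_0$ is compact. A neighborhood $\M$ of it is thus proper over a smaller
$B$. We have obtained an analytic Hilbert quotient $R^\circ\to\M$ of an invariant open
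neighborhood $R^\circ$ of $R_0$.

\emph{Equality of $R^\circ$ and $R$.} Suppose that nonstable sheaves outside $R^\circ$ occur
over a sequence $t_i\to0$. The complement of $R^\circ$ is closed and invariant, so we may take
them polystable. By induction, their stable summands subconverge to semistable sheaves on
$S_0$. With suitable frames, the direct sums converge to a point of $R_0\subset R^\circ$, a
contradiction. After shrinking $B$, the set $R^\circ$ therefore contains all nonstable sheaves.

Every stable sheaf deforms to all nearby fibers, including special ones. By (P1), if $S_0$ has
no stable sheaf with character $u$, then no fiber has one. Otherwise we may assume that every
fiber of $R^\circ$ contains a stable point. For special $t$, the compact space $\M_t$ then maps
to the irreducible projective moduli space, and its image contains an open set. The map is thus
surjective, and $R_t^\circ$ contains all stable sheaves on $S_t$.

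Now let $F$ be stable on any fiber. It is a limit of stable sheaves $F_i$ on special fibers. By
properness and (Q3), a subsequence of the $F_i$ also converges to a sheaf $F'$ represented in
$R^\circ$. Semicontinuity gives a nonzero map $F\to F'$, which is an isomorphism by stability.
Hence $R^\circ=R$.

Finally, the closed orbits are exactly the polystable sheaves. The orbit closure of $F$ contains
$\gr F$. Conversely, if $F'$ lies in the orbit closure of a polystable sheaf
$\bigoplus F_j^{n_j}$, then $\dim\Hom(F_j,F')\ge n_j$ for all $j$, which forces
$F'\simeq\bigoplus F_j^{n_j}$. Every flat family over a reduced base is locally induced from
$R$. The last assertion now follows from (Q1) and (Q2).
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{K3}: K\"ahlerness and deformation type}
\label{final}

\begin{proposition}\label{small deformation}
Let $S$ be a nonprojective K3 surface or two-dimensional torus, and let $\omega$ be
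$v$-generic. Then $M_v(S,\omega)$ is isomorphic to fibers arbitrarily close to the center of a
proper flat deformation of a projective moduli space. The latter is taken on a K3 or abelian
surface of Picard number one, for a Mukai vector with the rank, square and divisibility of $v$.
In particular, $M_v(S,\omega)$ is a compact K\"ahler space.
\end{proposition}

\begin{proof}
We may assume that $\Delta\ge0$. Apply Proposition~\ref{relative} to $u=(r,0,-\Delta/2r)$. The
space $\M$ is reduced and proper over $B$. Outside a proper analytic subset of $B$, it is
therefore flat with reduced fibers. If $Q=0$, then $B_Q=B$. Otherwise $B_Q$ is a totally real
submanifold of maximal dimension, namely the fixed locus of the antiholomorphic involution
given by reflection in $Q$ and reversal of orientation \cite[Section~2.3]{Ve}. In both cases
$B_Q$ lies in no proper analytic subset. Since special points are dense in $B_Q$, there is a
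special $t_0\in B_Q$ near which the family is flat with reduced fibers.

The fiber $\M_{t_0}$ is a projective moduli space as in the statement. By
Proposition~\ref{recurrence}, there are $t_i\to t_0$ for which $\M_{t_i}$ is the coarse moduli
space $M_v(S,\omega)$. Small flat deformations of a normal compact K\"ahler space with rational
singularities are K\"ahler \cite[Proposition~5]{N1}. This applies to $\M_{t_0}$ by (P1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $S$ is projective, then $M_v(S,\omega)$ is projective by Lemma~\ref{walls}(iii) and
\cite[Theorem~4.3.4]{HL}. If $S$ is nonprojective and $\NS(S)_\Q\ne0$, apply
Theorem~\ref{embedding} and Proposition~\ref{N Kahler}.

If $\NS(S)_\Q=0$, the K\"ahler surface $S$ contains no curves. It is thus minimal of algebraic
dimension zero, and so is a K3 surface or a torus by Kodaira's classification. Every K\"ahler
class on it is $v$-generic, and Proposition~\ref{small deformation} applies.
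\end{proof}

\begin{proof}[Proof of Theorem~\ref{K3}]
By Lemma~\ref{walls}(iii) and (P2), we may assume that $S$ is nonprojective. It suffices to prove
the assertions for all fibers $\M_t$ near $t_0$ in the family of
Proposition~\ref{small deformation}. These fibers are normal and K\"ahler.

Stable sheaves give smooth points. A polystable sheaf which is not stable deforms summand by
summand, and so defines a local section of $\M\to B$. By (P2), the values of this section at
special points are singular in their fibers. Special points are dense and smoothness of a flat
map is open, so all its values are singular. Hence the regular locus of $\M_t$ is its stable
locus.

Every flat deformation of a $\Q$-factorial terminal projective symplectic variety is locally
trivial \cite[Main Theorem]{N3}. By (P2), this gives local triviality unless $m=v_0^2=2$.

In that case, let $\pi:Y\to\M_{t_0}$ be the projective symplectic resolution. It extends to a
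morphism of Kuranishi families over a finite surjection
$\operatorname{Def}(Y)\to\operatorname{Def}(\M_{t_0})$ \cite[Theorem~2.2]{N2}. Each nearby
$\M_t$ is therefore resolved by a small deformation $Y'$ of $Y$, which is hyperk\"ahler of
$OG10$-type. Since $\M_t$ is singular, the resolution contracts a curve. The
Beauville--Bogomolov dual of this curve is a nonzero class of type $(1,1)$, orthogonal to
$\pi^*H^2(\M_{t_0},\Q)$. That orthogonal complement has dimension $24-23=1$, so it remains of type
$(1,1)$ on $Y'$. The locus where it does so maps onto the locally trivial deformation space of
$\M_{t_0}$ \cite[Section~4]{BL}. Our family is thus locally trivial in every case. For $m=1$ it is
a smooth deformation of a manifold of $K3^{[n]}$-type, and (iii) follows.

A locally trivial family is topologically trivial, compatibly with the regular loci
\cite[Section~5]{AV}. Thus $\M_t$ is irreducible with simply connected regular locus, and it has
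no nontrivial connected finite quasi-\'etale cover. Its singularities are rational, so reflexive
forms extend to a resolution \cite{KS}, which we may take to be K\"ahler. Hodge symmetry on the
resolution and semicontinuity give
$$
h^0(\M_t,\Omega^{[k]})=h^k(\M_t,\cO)\le h^k(\M_{t_0},\cO).
$$
By (P2), the right side is one for even $k\le v^2+2$, and zero otherwise. The powers of Mukai's
symplectic form on the stable locus \cite{Mu} attain these bounds. This proves (i).

Let $\F$ be the tautological family on the stable part of $R$. The sheaf $\F\otimes W(\F)^\vee$
descends to a quasi-universal family on the stable part of $\M$. The Mukai homomorphisms of the
stable loci are therefore parallel in $t$. They are defined on the orthogonal complement of
$e^{-\xi/r}v$ in $e^{-\xi/r}H^*(S,\Z)$, and untwisting identifies them with the usual ones.
Parallel transport of the isometry in (P2) lifts each of them to an isometry onto $H^2(\M_t,\Z)$.
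By (P2), this isometry sends the period of $S_t$ to the period of $\M_t$ whenever $t$ is special.
Both periods vary continuously, so it does so for every $t$. This proves (ii).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AR} A.~Abasheva and V.~Rogov, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, arXiv:2112.10921.
\bibitem{AK} L.~\'Alvarez-C\'onsul and A.~King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).
\bibitem{AV} E.~Amerik and M.~Verbitsky, \emph{Contraction centers in families of hyperk\"ahler manifolds}, Selecta Math. 27 (2021).
\bibitem{BL} B.~Bakker and C.~Lehn, \emph{A global Torelli theorem for singular symplectic varieties}, J. Eur. Math. Soc. 23 (2021).
\bibitem{BLP} C.~B\u anic\u a and J.~Le Potier, \emph{Sur l'existence des fibr\'es vectoriels holomorphes sur les surfaces non-alg\'ebriques}, J. reine angew. Math. 378 (1987).
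\bibitem{BPS} C.~B\u anic\u a, M.~Putinar and G.~Schumacher, \emph{Variation der globalen Ext in Deformationen kompakter komplexer R\"aume}, Math. Ann. 250 (1980).
\bibitem{Bi} J.~Bingener, \emph{Offenheit der Versalit\"at in der analytischen Geometrie}, Math. Z. 173 (1980).
\bibitem{BS1} N.~Buchdahl and G.~Schumacher, \emph{Polystability and the Hitchin--Kobayashi correspondence}, arXiv:2002.03548.
\bibitem{BS2} N.~Buchdahl and G.~Schumacher, \emph{An analytic application of Geometric Invariant Theory}, I and II, J. Geom. Phys. 165 (2021) and 175 (2022).
\bibitem{BF} R.-O.~Buchweitz and H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. 137 (2003).
\bibitem{Do} S.~Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
\bibitem{DK} S.~Donaldson and P.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.
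\bibitem{Fl} H.~Flenner, \emph{Eine Bemerkung \"uber relative Ext-Garben}, Math. Ann. 258 (1981).
\bibitem{GT} D.~Greb and M.~Toma, \emph{Moduli spaces of sheaves that are semistable with respect to a K\"ahler polarisation}, arXiv:1807.05928.
\bibitem{He} P.~Heinzner, \emph{Geometric invariant theory on Stein spaces}, Math. Ann. 289 (1991).
\bibitem{HHL} P.~Heinzner, A.~Huckleberry and F.~Loose, \emph{K\"ahlerian extensions of the symplectic reduction}, J. reine angew. Math. 455 (1994).
\bibitem{Hi} H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. 97 (1975).
\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem{KLS} D.~Kaledin, M.~Lehn and Ch.~Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. 164 (2006).
\bibitem{KS} S.~Kebekus and C.~Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021).
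\bibitem{LS} M.~Lehn and Ch.~Sorger, \emph{La singularit\'e de O'Grady}, J. Algebraic Geom. 15 (2006).
\bibitem{Li} M.-L.~Li, \emph{Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, I}, arXiv:2611.11925.
\bibitem{LiuShen} K.~Liu and Y.~Shen, \emph{Limits of hyperk\"ahler manifolds and moduli spaces of sheaves on K3 surfaces}, arXiv:2605.18065.
\bibitem{Ma} E.~Markman, \emph{Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type}, in Algebraic and Complex Geometry, Springer, 2014.
\bibitem{MYY} H.~Minamide, S.~Yanagida and K.~Yoshioka, \emph{Some moduli spaces of Bridgeland's stability conditions}, Int. Math. Res. Not. (2014).
\bibitem{Mi} K.~Miyajima, \emph{Kuranishi family of vector bundles and algebraic description of the moduli space of Einstein--Hermitian connections}, Publ. RIMS 25 (1989).
\bibitem{Mu} S.~Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984).
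\bibitem{N1} Y.~Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. reine angew. Math. 539 (2001).
\bibitem{N2} Y.~Namikawa, \emph{Deformation theory of singular symplectic $n$-folds}, Math. Ann. 319 (2001).
\bibitem{N3} Y.~Namikawa, \emph{On deformations of $\Q$-factorial symplectic varieties}, J. reine angew. Math. 599 (2006).
\bibitem{OG} K.~O'Grady, \emph{Desingularized moduli spaces of sheaves on a K3}, J. reine angew. Math. 512 (1999).
\bibitem{Per} A.~Perego, \emph{K\"ahlerness of moduli spaces of stable sheaves over non-projective K3 surfaces}, Algebr. Geom. 6 (2019).
\bibitem{PR1} A.~Perego and A.~Rapagnetta, \emph{Deformation of the O'Grady moduli spaces}, J. reine angew. Math. 678 (2013).
\bibitem{PR2} A.~Perego and A.~Rapagnetta, \emph{Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces}, Algebr. Geom. 10 (2023).
\bibitem{PR3} A.~Perego and A.~Rapagnetta, \emph{The second integral cohomology of moduli spaces of sheaves on K3 and Abelian surfaces}, Adv. Math. 440 (2024).
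\bibitem{PT} A.~Perego and M.~Toma, \emph{Moduli spaces of bundles over non-projective K3 surfaces}, Kyoto J. Math. 57 (2017).
\bibitem{Ra} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
\bibitem{Sh} N.~Shah, \emph{Uniformly distributed orbits of certain flows on homogeneous spaces}, Math. Ann. 289 (1991).
\bibitem{ST} Y.-T.~Siu and G.~Trautmann, \emph{Deformations of coherent analytic sheaves with compact supports}, Mem. Amer. Math. Soc. 29 (1981), no.~238.
\bibitem{Sn} D.~Snow, \emph{Reductive group actions on Stein spaces}, Math. Ann. 259 (1982).
\bibitem{Sz} G.~Sz\'ekelyhidi, \emph{The K\"ahler--Ricci flow and K-polystability}, Amer. J. Math. 132 (2010).
\bibitem{To1} M.~Toma, \emph{Properness criteria for families of coherent analytic sheaves}, arXiv:1710.01484.
\bibitem{To2} M.~Toma, \emph{Bounded sets of sheaves on relative analytic spaces}, Ann. H. Lebesgue 4 (2021).
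\bibitem{UY} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Va} J.~Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math. Ann. 283 (1989).
\bibitem{Ve} M.~Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds: an erratum}, arXiv:1708.05802.
\bibitem{Y1} K.~Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
\bibitem{Y2} K.~Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv. Stud. Pure Math. 45 (2006).
\end{thebibliography}

\end{document}
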